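# Functional Differencing under Sample Selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many outcomes are observed only for units that select into the sample. In short panels with fixed effects in both the outcome and the selection equation, existing corrections either restrict the distribution of the effects, or need an exclusion restriction and converge more slowly than root-$n$. We show that functional differencing removes both effects exactly from Heckman's model with correlated normal errors. With three periods, all parameters have a root-$n$ consistent, asymptotically normal estimator. This requires no restriction on the effects, no excluded variable, and no continuous covariate. With two periods, continuously distributed effects, and a selection index that changes over time, we find all moment restrictions. The outcome coefficients then have a regular root-$n$ estimator if and only if an exclusion restriction holds, and the error correlation never has one. The moment restrictions extend to networks with two-way effects.

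## 1 Introduction

Wages are recorded for those who work, and trade flows for countries that trade. The model of Heckman (1979) is the standard way to account for such selection. With repeated observations, one would like to allow for fixed effects in both of its equations. Differencing removes the effect from the outcome equation, but the selection bias that remains depends nonlinearly on the other effect.

One line of work models the distribution of the effects given the covariates (Wooldridge, 1995; Semykina and Wooldridge, 2010). It delivers root-$n$ estimators, which rely on that model being correct. Another estimates the effects and corrects the resulting bias (Fernández-Val and Vella, 2011). It requires the number of periods $T$ to grow.

The benchmark for fixed $T$ and unrestricted effects is Kyriazidou (1997). She compares periods in which the selection index is nearly the same, so that the selection bias nearly cancels. Her method does not need normal errors. However, it needs an excluded variable and an index whose change has positive density at zero, and it converges more slowly than $n^{-1/2}$. Kyriazidou (2001) and Sakamoto (2024) extend it to dynamic and dyadic panels. Baltagi, Jiménez-Martín, Labeaga and al Sadoon (2023) show that no correction is needed when the covariates of the two equations are unrelated.

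To our knowledge, it has remained unknown whether the model can be estimated at the root-$n$ rate with fixed $T$ and unrestricted effects, even under normality. There is reason for pessimism, since the selection equation is a fixed-effects probit, whose two-period information bound is zero (Chamberlain, 2010).

In this paper we answer the question. The table shows when a regular root-$n$ estimator exists. The negative entries hold for continuously distributed effects and a selection index that changes with probability one.

| | $T=2$, no exclusion | $T=2$, exclusion | $T\geq 3$ |
|---|---|---|---|
| Outcome coefficients $\beta$, scale $\sigma$ | no | yes | yes |
| Selection coefficients $\gamma$, correlation $\rho$ | no | no (yes for $\gamma/\rho$) | yes |

We build on functional differencing (Bonhomme, 2012), which obtains moment restrictions from the null space of a conditional expectation operator. Bonhomme and Dano (2024) show that the method applies to general designs of latent effects, and they solve Gaussian linear models by orthogonal projection and deconvolution. Our main observation is that differentiating a selection probability produces the density of the outcome for a marginal participant. That density is again Gaussian and linear in the effects. Two rounds of differential operators therefore remove both effects. Deconvolution then exposes kinks in the distribution of outcomes, which identify the parameters.

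Several other ingredients are borrowed. The integration by parts is in the spirit of Stein (1981). Our two-period moments use a reflection, related to the symmetry arguments of Honoré (1992) and to conditioning on order statistics (Kalbfleisch, 1978; Liang and Qin, 2000). The zero-information argument follows Chamberlain (1986, 2010); Bonhomme, Jochmans and Weidner (2026) describe the geometry behind it. Estimation follows Carrasco and Florens (2000) and Domínguez and Lobato (2004).

Section 2 sets up the model and Section 3 derives the moment restrictions. Sections 4 and 5 treat panels with three and two periods. Section 6 discusses limitations. Proofs not given in the text are in the Appendix.

## 2 Selection models with effects in both equations

### 2.1 Description and examples

A unit contributes $T$ observations, generated by

$$Y^*=X\beta+RA+\varepsilon,\qquad D^*=Z\gamma+RB+U,\qquad D_t=\mathbf 1\{D_t^*\ge0\},\qquad Y_t=D_tY_t^*.\tag{1}$$

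We observe $(Y,D,W)$, where $W=(X,Z)$. The known $T\times r$ matrix $R$ has rank $r\geq 1$, and $A,B\in\mathbb R^r$ are latent.

In the *panel model*, $R$ is a column of ones. In the trade model of Helpman, Melitz and Rubinstein (2008), observations are country pairs, and the columns of $R$ span the exporter and importer indicators.

### 2.2 Probabilistic framework

**Assumption 1.** The pairs $(\varepsilon_t,U_t)$ are i.i.d. over $t$ and independent of $(W,A,B)$. They are bivariate normal with mean zero, variances $\sigma^2>0$ and $1$, and correlation $\rho$, where $0<|\rho|<1$.

The joint distribution of $(W,A,B)$ is unspecified. The case $\rho=0$ is left out because it involves no selection bias. We write

$$\lambda=\rho\sigma,\qquad \nu=\sigma^2-\lambda^2,\qquad m=X\beta,\qquad z=Z\gamma,\qquad c=m-\lambda z .$$

Let $\Phi$ be the standard normal distribution function, and $\varphi_v$ the centered normal density with variance $v$ in each coordinate. Let $\Pi$ be the orthogonal projector on $H=\{e\in\mathbb R^T:e'R=0\}$. Bars denote averages over $t$.

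For estimation in the panel model we add the following.

**Assumption 2.** We observe $n$ i.i.d. units. The covariates are bounded, $\mathbb E[X'\Pi X]$ and $\mathbb E[Z'\Pi Z]$ are nonsingular, and $\gamma\ne0$.

This allows for $X=Z$, binary covariates, and time dummies.

A *submodel* $P_\tau$ moves $\theta=(\beta,\gamma,\sigma,\rho)$ along a smooth path and multiplies the law of $(W,A,B)$ by $1+\tau\ell$, where $\ell(W,A,B)$ is bounded with mean zero. An estimator $\widehat\chi$ of $\chi(\theta)$ is *regular* if $\sqrt n(\widehat\chi-\chi(\theta_{1/\sqrt n}))$ has a limit law under $P^n_{1/\sqrt n}$, and this law is the same for all submodels, including the constant one.

## 3 Functional differencing by differential operators

We look for functions $\psi$ of the data such that $\mathbb E[\psi\mid W,A,B]=0$. Fix $(W,A,B)=(w,a,b)$. On the event that all observations are selected, $Y$ has sub-density

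$$f(y\mid w,a,b)=\prod_t\varphi_{\sigma^2}(\varepsilon_t)\,\Phi(x_t),\qquad \varepsilon_t=y_t-m_t-(Ra)_t,\qquad x_t=\frac{z_t+(Rb)_t+\lambda\varepsilon_t/\sigma^2}{\sqrt{1-\rho^2}} .$$

Factoring the joint density of $(\varepsilon_t,U_t)$ in its two possible orders shows that, as a function of $y_t$,

$$\varphi_{\sigma^2}(\varepsilon_t)\,\varphi_1(x_t)\ \propto\ \varphi_\nu\big(y_t-c_t-(R(a-\lambda b))_t\big).\tag{2}$$

For $e\in H$, let $\partial_e$ be the derivative in direction $e$, and define

$$P_e=e'(y-m)+\sigma^2\partial_e,\qquad Q_e=e'(y-c)+\nu\,\partial_e .$$

The $P_e$ commute with each other, and so do the $Q_e$. Their adjoints $P_e^*$ and $Q_e^*$ are obtained by changing the sign of $\partial_e$.

A *circuit* is a minimal linearly dependent set of rows of $R$. Each circuit is the support of a vector $e\in H$, unique up to scale. Choose one such vector for each of the $J$ circuits. Let $\mathcal P=\prod_eP_e$ and $\mathcal Q=\prod_eQ_e$, with products over these vectors, and let $k=J-(T-r)+1$.

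Suppose that $T>2r$. Since $e'R=0$,

$$\mathcal Pf=\sigma^{2J}\prod_t\varphi_{\sigma^2}(\varepsilon_t)\cdot\Big(\prod_e\partial_e\Big)\prod_t\Phi(x_t).$$

Expand $\prod_e\partial_e$ into monomials. For a given monomial, let $I$ be the set of coordinates it differentiates. This set meets every circuit, so the rows outside $I$ are linearly independent. Hence $|I|\ge T-r>r$, and $I$ itself contains a circuit, with vector $e$ say.

By (2), the corresponding term of $\mathcal Pf$ has the form

$$p(y)\prod_{t\in I}\varphi_\nu\big(y_t-c_t-(R(a-\lambda b))_t\big)\prod_{t\notin I}\varphi_{\sigma^2}(\varepsilon_t)\Phi(x_t),$$

where $p$ is a polynomial of degree at most $J-|I|\le k-1$. Because $e$ is supported in $I$ and $e'R=0$, applying $Q_e$ to this term replaces $p$ by $\nu\partial_ep$. So $Q_e^k$ annihilates the term, and therefore $\mathcal Q^k\mathcal Pf=0$. Integrating by parts gives our first result.

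**Proposition 1.** *Let Assumption 1 hold and $T>2r$. Let $h$ be a smooth function whose derivatives of all orders grow at most polynomially. Then*

$$\mathbb E\Big[D_1\cdots D_T\,\big(\mathcal P^*(\mathcal Q^*)^kh\big)(Y)\ \Big|\ W,A,B\Big]=0.\tag{3}$$

These restrictions are not vacuous. Take $h=1$, and evaluate the moment function at $(m+d,c+d)$ instead of $(m,c)$. Its conditional mean is a polynomial in $d$ whose leading term is a positive multiple of $\prod_e(-e'd)^{k+1}$.

In the trade model, Proposition 1 applies to any four exporters and four other importers, for which $T=16$ and $r=7$. In the panel model it applies as soon as $T\geq 3$.

## 4 Panels with three or more periods

### 4.1 Identification

Let $T=3$ in the panel model. The circuits are the three pairs of periods, and $k=2$. For $\omega\in H$, take $h_\omega(y)=e^{i\omega'y}$ and let

$$\psi_\omega=D_1D_2D_3\,\big(\mathcal P^*(\mathcal Q^*)^2h_\omega\big)(Y).$$

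This is $D_1D_2D_3e^{i\omega'Y}$ times a polynomial of degree nine in $\Pi Y$. It depends on the parameters through $\vartheta=(\Pi m,\Pi c,\sigma^2,\nu)$.

**Proposition 2.** *Let Assumption 1 hold, and fix $W=w$. Let $\tilde\psi_\omega$ be the moment function at a candidate value $\tilde\vartheta$ with $\tilde\sigma^2>\tilde\nu>0$. For every distribution of $(A,B)$ given $W=w$, the following are equivalent:*

*(i) $\mathbb E[\tilde\psi_\omega\mid W=w]=0$ for all $\omega\in H$.*

*(ii) $\tilde\vartheta=\vartheta$.*

*Moreover, there is no nonzero direction in which the derivative of these expectations at $\tilde\vartheta=\vartheta$ vanishes for all $\omega$.*

Identification thus holds globally and to first order, at each value of the covariates separately. This is why no exclusion restriction is needed.

### 4.2 Estimation

Let $\pi=\lambda\gamma$ and $\eta=(\beta,\pi,\sigma^2,\nu)$, so that $c=X\beta-Z\pi$. Define

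$$\Psi_\eta(\omega,\xi)=e^{i\xi'\operatorname{vec}W}\psi_\omega ,\qquad \widehat\eta\in\operatorname*{argmin}_{\eta\in\mathcal K}\int\Big|\frac1n\sum_{j=1}^n\Psi_{\eta,j}(\omega,\xi)\Big|^2d\mu(\omega,\xi).\tag{4}$$

Here $j$ indexes units and $\mu$ is the standard normal measure. The set $\mathcal K\subset\{\sigma^2>\nu>0\}$ is compact and has the true value in its interior. When $T>3$, we stack the functions $\Psi_\eta$ over all triples of periods.

The sign of $\lambda$ is recovered from the monotonicity used by Manski (1987). We set

$$\widehat\lambda=\operatorname{sign}\Big(\sum_j\widehat\pi'Z_j'\Pi D_j\Big)\sqrt{\widehat\sigma^2-\widehat\nu},\qquad\widehat\gamma=\widehat\pi/\widehat\lambda,\qquad\widehat\rho=\widehat\lambda/\widehat\sigma .$$

**Proposition 3.** *In the panel model with $T\ge3$, let Assumptions 1 and 2 hold. For every distribution of $(A,B)$ given $W$, the estimator $(\widehat\beta,\widehat\gamma,\widehat\sigma,\widehat\rho)$ is regular, root-$n$ consistent, and asymptotically normal with mean zero.*

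The estimator involves no bandwidth, regularization, or estimate of the effects. Lemma 2 in the Appendix gives the influence function of $\widehat\eta$.

## 5 Panels with two periods

### 5.1 Characterization

Let $T=2$, and let $\Delta$ denote the difference between periods 2 and 1. Define

$$\alpha=\gamma/\lambda,\qquad\kappa=\Delta Z'\alpha,\qquad\zeta=\Delta X'\beta-\sigma^2\kappa,\qquad S=\Delta Y^*-\zeta .$$

The variable $S$ is observed, given the parameters, when $D_1D_2=1$.

Let $L=\Delta D^*$. Given $(W,A,B)$, the differences $(S,L)$ are independent of the averages $(\bar Y^*,\bar D^*)$. They are normal with mean $(\sigma^2\kappa,\lambda\kappa)$, and their density is

$$p(s,l)\ \propto\ \exp\Big(\frac{\kappa s}{2}-\frac{s^2-2\lambda sl+\sigma^2l^2}{4\nu}\Big).\tag{5}$$

Both periods are selected when $|L|\le2\bar D^*$. This event and the quadratic form in (5) are unchanged by $(s,l)\mapsto(-s,-l)$. It follows that

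$$\text{on }\{D_1D_2=1\},\text{ the sub-density of }(\bar Y,S)\text{ is }e^{\kappa s/2}\text{ times an even function of }s.\tag{6}$$

Thus, among units selected twice and given $|S|$, the sign of $S$ follows a logit model with index $\kappa|S|$ that is free of both effects. The next result shows that there are no other moment restrictions.

**Proposition 4.** *Let Assumption 1 hold. Fix $W=w$ with $\Delta z\ne0$, and suppose that $(A,B)$ has a density given $W=w$. For an integrable function $\psi(Y,D)$, the following are equivalent:*

*(i) $\mathbb E[\psi\mid W=w,A,B]=0$ almost surely.*

*(ii) Almost surely $\psi=D_1D_2\,h(\bar Y,S)$, where $h(y,s)e^{\kappa s/2}$ is odd in $s$.*

### 5.2 Root-$n$ estimation and its limits

We say that *exclusion holds* if there is no vector $d$ such that $\Delta Z'\gamma=\Delta X'd$ almost surely. To estimate $\eta=(\beta,\alpha,\sigma^2)$, we use (4) with $\mathcal K\subset\{\sigma^2>0\}$ and the bounded moment functions

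$$\psi_\omega=D_1D_2\,\frac{\sin(\omega S)}{1+e^{\kappa S}},\qquad\omega\in\mathbb R.\tag{7}$$

These have conditional mean zero by (6), since $e^{\kappa s/2}/(1+e^{\kappa s})$ is even.

**Proposition 5.** *In the panel model with $T=2$, let Assumptions 1 and 2 hold.*

*(i) The parameter $\theta$ is point identified.*

*(ii) If exclusion holds, the estimator of $(\beta,\alpha,\sigma^2)$ is regular, root-$n$ consistent, and asymptotically normal with mean zero. The same is then true for $\gamma/\rho=\sigma\alpha$.*

*(iii) Suppose that $(A,B)$ has a density given $W$ and that $\Pr(\Delta Z'\gamma=0)=0$. Then neither $\rho$ nor $\gamma$ has a regular estimator. If exclusion fails, neither $\beta$ nor $\sigma$ has one.*

Part (iii) shows that the three periods in Proposition 3 cannot be reduced to two.

### 5.3 The role of normality

Property (6) does not depend on the probit form of selection. Suppose that the $\varepsilon_t$ are i.i.d. with a positive continuous density $f_\varepsilon$, and independent of $(W,A,G)$. Given these variables, let the $D_t$ be independent with success probabilities $G(\varepsilon_t+k_t)$. Here $k_t$ is a function of $W$, and $G$ is an arbitrary distribution function that may differ across units. Model (1) with $\rho>0$ is a special case, with $k_t=\sigma^2Z_t'\alpha$.

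**Proposition 6.** *(i) If $f_\varepsilon=\varphi_{\sigma^2}$, then (6) holds with $\kappa=\Delta k/\sigma^2$, for every $A$ and $G$.*

*(ii) Suppose that, for each $\Delta k$ in a set of positive Lebesgue measure, some bounded $h$ that is not almost everywhere zero satisfies $\mathbb E[D_1D_2h(Y)\mid W,A,G]=0$ for all $A$ and $G$. Then $f_\varepsilon$ is a normal density.*

In this class, the normal distribution plays the part that the logistic distribution plays in two-period binary choice.

## 6 Remarks on scope

The gains over Kyriazidou (1997) rely on a distributional assumption that she does not make. Our asymptotics hold at a fixed $\rho\neq0$, and we do not claim uniformity as $\rho\to0$. We also do not claim efficiency: polynomials of degree nine may be noisy in small samples, and other choices of $h$ and $\mu$ may do better. For networks, we have established valid and nontrivial moment restrictions, but not identification or rates of convergence.

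## Appendix

### A.1 Proof of Proposition 2

Proposition 1 shows that (ii) implies (i). For the rest, we may assume $\lambda>0$, replacing $Y$ by $-Y$ if necessary. We work on the plane $H$ and write $m,c$ for $\Pi m,\Pi c$. Let $V(v)=\prod_{t<t'}(v_{t'}-v_t)$.

**Deconvolution.** Let $f$ be the sub-density of $\Pi Y$ on $\{D_1D_2D_3=1\}$, given $W=w$. Write $\varepsilon=\lambda U+\sqrt\nu\,\varepsilon^0$, with $\varepsilon^0$ standard normal and independent of $(U,W,A,B)$. Then $\Pi Y^*=v+\sqrt\nu\,\Pi\varepsilon^0$, where $v=m+\lambda\Pi U$. All periods are selected when $\bar D^*+\min_t(v-c)_t/\lambda\ge0$, and $\bar D^*$ is independent of $v$. Hence $f=g*\varphi_\nu$, with

$$g(v)=\varphi_{\lambda^2}(v-m)\,F\big(\min_t(v-c)_t/\lambda\big),\qquad F(x)=\mathbb E\big[\Phi(\sqrt T(x+\bar z+B))\mid W=w\big].\tag{8}$$

The function $F$ is real analytic on $\mathbb R$, with $F'>0$ and limits $0$ and $1$.

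Let $\mathcal S_t$ be the open sector in which $(v-c)_t$ is the smallest coordinate. On $\mathcal S_t$, $g$ equals $g_t(v)=\varphi_{\lambda^2}(v-m)F((v-c)_t/\lambda)$, which is analytic on all of $H$. The sectors are separated by three rays starting at $c$. Across each open ray, $g$ is continuous and its normal derivative jumps, because $F'>0$.

Integrating by parts, $\mathbb E[\tilde\psi_\omega\mid W=w]$ is the Fourier transform of $\tilde{\mathcal Q}^2\tilde{\mathcal P}f$. Now $(e'y+\nu\partial_e)(g*\varphi_\nu)=((e'v)g)*\varphi_\nu$, and convolution with $\varphi_\nu$ is injective on tempered distributions. So (i) is equivalent to

$$V(v-\tilde c+a\partial)^2\ V(v-\tilde m+b\partial)\,g=0,\qquad a=\tilde\nu-\nu,\quad b=\tilde\sigma^2-\nu,\tag{9}$$

in the sense of distributions. Here $b>a$, and the true values are $a=0$ and $b=\lambda^2$.

We use the orthonormal coordinates

$$u=\frac{(v-c)_2-(v-c)_1}{\sqrt2},\qquad x=\sqrt{3/2}\,(v-c)_3,\qquad\text{in which}\qquad V(\partial)=\frac{\partial_u(3\partial_x^2-\partial_u^2)}{\sqrt2}.$$

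The ray between $\mathcal S_1$ and $\mathcal S_2$ is $\{u=0,\ x>0\}$. The coefficient of $\partial_u^3$ in $V(\partial)$ is nonzero. On $\mathcal S_3$, the factor $F$ in (8) is a function $F_0(x)$ of $x$ alone. Every argument below also applies after permuting the periods. Let $\delta$ be the Dirac mass.

**Lemma 1.** *Near a point of $\{u=0\}$, let $G$ equal $G_+$ for $u>0$ and $G_-$ for $u<0$. Suppose $G_\pm$ are analytic near that point and $G_+-G_-=u^jp(x)+O(u^{j+1})$, with $p\not\equiv0$. Let $\mathcal L$ be a differential operator of order $N>j$ with polynomial coefficients, in which $\partial_u^N$ has a constant coefficient $C\ne0$. Then $\mathcal LG$ is the sum of $Cj!\,p(x)\delta^{(N-j-1)}(u)$, of terms in lower derivatives of $\delta(u)$, and of a piecewise analytic function. In particular, the point lies in the support of $\mathcal LG$.*

*Proof.* Write $G=G_-+(G_+-G_-)\mathbf 1\{u>0\}$. For $q\le j$, $\partial_u^qG$ is piecewise analytic. For $q>j$, its most singular term is $j!\,p(x)\delta^{(q-j-1)}(u)$. Neither $\partial_x$ nor multiplication by a polynomial raises the order of a derivative of $\delta(u)$. ∎

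**Step 1: $\tilde\nu=\nu$.** Suppose $a\ne0$. If $b\ne0$, the operator in (9) has principal part $a^6b^3V(\partial)^3$. Lemma 1 with $N=9$ and $j=1$ then contradicts (9). If $b=0$, apply Lemma 1 to $G=V(v-\tilde m)g$ with $N=6$. Here $j\le2$, since at most one factor of $V(v-\tilde m)$ vanishes identically on $\{u=0\}$. This again contradicts (9). Hence $a=0$, and so $b>0$.

**Step 2: $\tilde c=c$.** Let $G=V(v-\tilde m+b\partial)g$. Equation (9) now reads $V(v-\tilde c)^2G=0$. So $G$ is supported on three lines through $\tilde c$, one parallel to each ray. By Lemma 1 with $N=3$ and $j=1$, the support of $G$ contains each ray. Each ray therefore lies on the line parallel to it, which gives $\tilde c=c$.

**Step 3: $\tilde m=m$ and $\tilde\sigma^2=\sigma^2$.** By Step 2, $V(v-\tilde m+b\partial)g_3$ vanishes on an open set, and hence on $H$ by analyticity. We have

$$V(v-\tilde m+b\partial)=b^3\,e^{-|v-\tilde m|^2/2b}\ V(\partial)\ e^{|v-\tilde m|^2/2b}.\tag{10}$$

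Therefore $V(\partial)[e^qF_0]=0$, where

$$q(v)=\frac{|v-\tilde m|^2}{2b}-\frac{|v-m|^2}{2\lambda^2}=q_1(x)+q_2(u).$$

With $K(x)=e^{q_1(x)}F_0(x)>0$, this equation is

$$q_2'(u)\,\Big\{3K''(x)-\big(q_2'(u)^2+3q_2''\big)K(x)\Big\}=0 .$$

Suppose $q_2'\not\equiv0$. Then $q_2'(u)^2+3q_2''$ does not depend on $u$, so $q_2'$ is a nonzero constant. This forces $b=\lambda^2$, so $q_1$ is affine, and $3K''=(q_2')^2K$. Thus $F_0$ is a linear combination of two real exponentials. This is impossible, because $F_0$ is bounded and nonconstant on $\mathbb R$.

Hence $q_2'\equiv0$, which means that $b=\lambda^2$ and $\tilde m_2-\tilde m_1=m_2-m_1$. Permuting the periods gives $\tilde m=m$. This proves (ii).

**Step 4: first-order identification.** Move $(\tilde m,\tilde c,a,b)$ from the true value in a direction $(\dot m,\dot c,\dot a,\dot b)$, with path parameter $\tau$. Let $\mathcal A_\tau=V(v-\tilde c+a\partial)^2$ and $\mathcal B_\tau=V(v-\tilde m+b\partial)$. If the derivative of the expectations vanishes for all $\omega$, the same deconvolution gives

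$$\dot{\mathcal A}\,\mathcal B_0\,g+\mathcal A_0\,\dot{\mathcal B}\,g=0.\tag{11}$$

By (10), $\mathcal B_0g$ vanishes on each sector. Also, $\mathcal A_0$ is multiplication by $V(v-c)^2$. So (11) and analyticity give $\dot{\mathcal B}g_3=0$ on $H$.

Differentiate (10), using that $q=0$ at $\tau=0$ and $V(\partial)F_0=0$. We obtain

$$0=V(\partial)[\dot qF_0]=\tfrac{3}{\sqrt2}\,\dot q_2'(u)F_0''(x),\qquad\dot q=-\frac{\dot b\,|v-m|^2}{2\lambda^4}-\frac{\dot m'(v-m)}{\lambda^2}.$$

As $F_0''\not\equiv0$, this gives $\dot b=0$ and $\dot m_1=\dot m_2$. By symmetry $\dot m=0$. Thus (11) reduces to $\dot{\mathcal A}G=0$, with $G=\mathcal B_0g$.

Near the open ray $\{u=0,x>0\}$, Lemma 1 gives $G=p(x)\delta'(u)+p_0(x)\delta(u)$, with $p$ nowhere zero. The factors of $\mathcal A_\tau$ commute, so we may write

$$\mathcal A_\tau=\mathcal R_\tau\,(u-\tau\dot c_u+\tau\dot a\,\partial_u)^2 .$$

Here $\dot c_u$ is the $u$-component of $\dot c$, and $\mathcal R_0$ is a polynomial with no zero on the open ray. We have $u^2G=0$, $u\delta=0$, $u\delta'=-\delta$ and $u\delta''=-2\delta'$. Hence

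$$0=\dot{\mathcal A}G=\mathcal R_0\big[-2\dot c_uu+\dot a(2u\partial_u+1)\big]G=\mathcal R_0\big[-3\dot a\,p\,\delta'+(2\dot c_u\,p-\dot a\,p_0)\,\delta\big].$$

So $\dot a=0$ and $\dot c_u=0$. The other rays give $\dot c=0$. ∎

### A.2 Proof of Proposition 3

We regard $\Psi_\eta$ as a random element of $L^2(\mu)$, with the real inner product. We write $\eta_0$ for the true value.

**Lemma 2.** *Suppose that $\Psi_\eta$ is twice continuously differentiable in $\eta$. Suppose that it and its first two derivatives are bounded in norm, uniformly on compact sets, by a variable whose second moment is bounded along each submodel. Suppose also that:*

*(a) $\mathbb E_\tau\Psi_{\eta(\tau)}=0$ along each submodel;*

*(b) $\mathbb E\Psi_\eta\neq0$ for every $\eta\ne\eta_0$ in $\mathcal K$;*

*(c) $\Gamma=\mathbb E\,\partial_\eta\Psi_{\eta_0}$ is injective.*

*Then the estimator (4) is regular, and*

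$$\sqrt n(\widehat\eta-\eta_0)=-(\Gamma^*\Gamma)^{-1}\frac1{\sqrt n}\sum_{j=1}^n\Gamma^*\Psi_{\eta_0,j}+o_p(1).\tag{12}$$

*Proof.* Let $\bar\Psi_\eta$ be the sample mean. At each $\eta$, $\mathbb E\|\bar\Psi_\eta-\mathbb E\Psi_\eta\|^2=O(1/n)$, and the same holds for first derivatives. The envelope provides a Lipschitz bound, so both converge uniformly on $\mathcal K$. Consistency follows from (b).

With probability tending to one, $(\partial_\eta\bar\Psi_{\widehat\eta})^*\bar\Psi_{\widehat\eta}=0$. Moreover, $\bar\Psi_{\widehat\eta}=\bar\Psi_{\eta_0}+(\Gamma+o_p(1))(\widehat\eta-\eta_0)$ and $\|\bar\Psi_{\eta_0}\|=O_p(n^{-1/2})$. Together with (c), these give (12).

Each submodel is differentiable in quadratic mean (see A.4), with score $\mathsf s$ say. Differentiating (a) gives $\mathbb E[\Psi_{\eta_0}\mathsf s]=-\Gamma\dot\eta$. So the influence function in (12) has covariance $\dot\eta$ with $\mathsf s$. Le Cam's third lemma yields regularity. ∎

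We now verify these conditions. Up to factors of modulus at most one that are free of $\eta$, $\Psi_\eta$ is a polynomial in $(\eta,\omega,W,\Pi Y^*)$. Since $W$ is bounded and $\Pi Y^*=\Pi X\beta+\Pi\varepsilon$, the envelope condition holds. Condition (a) is Proposition 1.

Suppose $\mathbb E\Psi_{\tilde\eta}=0$. By continuity in $(\omega,\xi)$ and uniqueness of Fourier transforms in $\xi$, statement (i) of Proposition 2 holds for almost every $w$ and every triple of periods. Hence $(\tilde\sigma^2,\tilde\nu)=(\sigma^2,\nu)$, and almost surely $\Pi X(\tilde\beta-\beta)=0$ and $\Pi Z(\tilde\pi-\pi)=0$. Assumption 2 gives (b). The same argument with the last part of Proposition 2 gives (c).

Finally,

$$\mathbb E[\pi'Z'\Pi D]=\frac\lambda T\sum_{t<t'}\mathbb E\Big[(z_{t'}-z_t)\big(\Phi(z_{t'}+B)-\Phi(z_t+B)\big)\Big].\tag{13}$$

By Assumption 2 this has the sign of $\lambda$. So the estimated sign is correct with probability tending to one, also under contiguous alternatives. The delta method completes the proof. ∎

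### A.3 Proof of Proposition 4

Statement (ii) implies (i) by (6). Suppose that (i) holds. Denote by $h_{11}(\bar Y,S)$, $h_{10}(Y_1)$, $h_{01}(Y_2)$ and $h_{00}$ the values of $\psi$ on the four selection patterns.

Let $M(y,d)=\mathbb E[\psi\mid\bar Y^*=y,\bar D^*=d]$, which does not depend on $(A,B)$. Given $(A,B)=(a,b)$, the pair $(\bar Y^*,\bar D^*)$ is normal with mean $(\bar m+a,\bar z+b)$ and a fixed nonsingular covariance matrix.

By (i), the Laplace transform of $M$ times a Gaussian density converges absolutely and vanishes on a set of positive measure. The domain of convergence is convex, and the transform is analytic in its interior. Hence $M=0$ almost everywhere.

Up to null sets, $D=(0,1)$ when $L>2|\bar D^*|$, and $D=(1,0)$ when $L<-2|\bar D^*|$. For $d>0$, define

$$M_1(y,d)=\mathbb E\big[h_{01}(y+\Delta Y^*/2)\mathbf 1\{L>2d\}+h_{10}(y-\Delta Y^*/2)\mathbf 1\{L<-2d\}\big].$$

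Then

$$M(y,-d)=M_1(y,d)+h_{00}\Pr(|L|<2d),\qquad M(y,d)=M_1(y,d)+\mathbb E\big[h_{11}(y,S)\mathbf 1\{|L|\le2d\}\big].$$

For almost every $y$, all terms converge absolutely and are locally absolutely continuous in $d>0$. Letting $d\to\infty$ in the first identity gives $h_{00}=0$. Hence $M_1=0$, and the last term of the second identity is zero as well.

Given $L=l$, $\Delta Y^*$ is normal with mean $\Delta c+\lambda l$ and variance $2\nu$. Also, $L$ is normal with mean $\Delta z$ and variance $2$. Differentiate $M_1=0$ in $d$, and set $l=2d$ and $x=y+\lambda l/2$. For almost all $x\in\mathbb R$ and $l>0$,

$$e^{l\Delta z}\,(h_{01}*\varphi_{\nu/2})(x+\Delta c/2)+(h_{10}*\varphi_{\nu/2})(x-\Delta c/2)=0 .$$

Since $\Delta z\ne0$, both convolutions vanish. Completeness of the normal location family gives $h_{01}=h_{10}=0$ almost everywhere.

Last, differentiate $\mathbb E[h_{11}(y,S)\mathbf 1\{|L|\le2d\}]=0$ in $d$ and use (5). For almost all $y$ and $l>0$,

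$$\int h_{11}(y,s)\,e^{\kappa s/2}\,e^{-s^2/4\nu}\cosh\Big(\frac{\lambda sl}{2\nu}\Big)\,ds=0 .$$

As $\lambda\ne0$, uniqueness of Laplace transforms shows that the even part of $h_{11}(y,s)e^{\kappa s/2}$ is zero. ∎

### A.4 Proof of Proposition 5

Fix $W=w$, and let $f$ be the sub-density of $\Delta Y$ on $\{D_1D_2=1\}$. As in (8), with $T=2$,

$$f=g*\varphi_{2\nu},\qquad g(v)=\varphi_{2\lambda^2}(v-\Delta m)\,F\Big(-\frac{|v-\Delta c|}{2|\lambda|}\Big).$$

The function $g$ has exactly one point of non-differentiability, namely $\Delta c$.

**Part (i).** Suppose that $f=\tilde g*\varphi_{2\tilde\nu}$ is a second representation of this form. If $\tilde\nu>\nu$, then $g=\tilde g*\varphi_{2(\tilde\nu-\nu)}$ is smooth, which is false. By symmetry $\tilde\nu=\nu$, so $\nu$, $g$ and $\Delta c$ are identified.

The restriction of $g$ to $v>\Delta c$ extends analytically to $\mathbb R$. The ratio of this extension to $\varphi_{2\lambda^2}(v-\Delta m)$ tends to one as $v\to-\infty$. This identifies $\lambda^2$ and $\Delta m$. Assumption 2 then identifies $\beta$ and $\pi$, and (13) identifies the sign of $\lambda$.

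**Part (ii).** We apply Lemma 2. The first two derivatives of (7) are bounded by a polynomial in $|\omega|$ and $|\Delta Y^*|$, and (a) follows from (6).

The conditional mean of (7) at a candidate $(\tilde\zeta,\tilde\kappa)$ is a sine transform. It vanishes for all $\omega$ if and only if $f(\tilde\zeta+s)e^{-\tilde\kappa s/2}$ is even in $s$. Now

$$f(y)e^{-\tilde\kappa y/2}\ \propto\ \int g(v)e^{-\tilde\kappa v/2}\,\varphi_{2\nu}(y+\nu\tilde\kappa-v)\,dv .$$

So evenness means that $g(v)e^{-\tilde\kappa v/2}$ is symmetric about $\tilde\zeta+\nu\tilde\kappa$. The center of symmetry must be the unique kink $\Delta c$. This also holds at the true values, so $e^{(\kappa-\tilde\kappa)v/2}$ is symmetric about $\Delta c$. Hence $\tilde\kappa=\kappa$ and $\tilde\zeta=\zeta$.

If this holds almost surely, then $\tilde\alpha=\alpha$ and $\Delta X'(\tilde\beta-\beta)=(\tilde\sigma^2-\sigma^2)\kappa$. Exclusion gives $\tilde\sigma^2=\sigma^2$, and then $\tilde\beta=\beta$. This is (b).

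For (c), let $f_0(s)=f(\zeta+s)e^{-\kappa s/2}$, which is even, positive and smooth. Suppose the derivative of the conditional moments in direction $(\dot\zeta,\dot\kappa)$ vanishes for all $\omega$. Then $\dot\zeta(f_0'+\kappa f_0/2)-\dot\kappa sf_0/2$ is even, that is,

$$\dot\zeta f_0'(s)=\dot\kappa\,s\,f_0(s)/2 .$$

If $\dot\zeta\ne0$, then $f$ is proportional to a normal density, and hence so is $g$. This contradicts the kink. So $\dot\zeta=0$, and then $\dot\kappa=0$. Exclusion and Assumption 2 give $\dot\eta=0$ as before.

**Part (iii).** Consider the path that multiplies $\lambda$ and $\gamma$ by $1+\tau$ and keeps $(\beta,\sigma)$ fixed. If exclusion fails, then $\kappa=\Delta X'd$ almost surely for some $d\ne0$. In that case consider also the path $(\beta+\tau d,\sigma^2+\tau)$ with $(\lambda,\gamma)$ fixed. Both paths leave $\zeta$ and $\kappa$ unchanged.

Every submodel for the latent data $(W,A,B,Y^*,D^*)$ is differentiable in quadratic mean, because $(Y^*,D^*)$ is conditionally normal and $W$ is bounded. The observed data $O$ are a fixed function of the latent data. Differentiability is preserved under such a map, and the new score is the conditional expectation of the old one (van der Vaart, 1998, Lemma 25.34).

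Let $\mathsf s$ be the observed-data score along one of the two paths, with the law of $(W,A,B)$ held fixed. By (6), the likelihood ratios along this path are even in $S$ on $\{D_1D_2=1\}$, given $(W,\bar Y)$. Hence $\mathsf s$ is even in $S$ there.

Let $\psi$ be square integrable with mean zero, and orthogonal to $\mathbb E[\ell\mid O]$ for all bounded mean-zero $\ell(W,A,B)$. Then $\mathbb E[\psi\mid W,A,B]=0$. Proposition 4 and (6) give $\mathbb E[\psi\,\mathsf s]=0$. So $\mathsf s$ lies in the $L^2$ closure of the functions $\mathbb E[\ell\mid O]$.

Now combine the path with the factor $1-\tau\ell$. The resulting score is $\mathsf s-\mathbb E[\ell\mid O]$, so its Fisher information $\mathcal I$ can be made arbitrarily small. By the Hellinger bound for product measures, the total variation distance between $P_0^n$ and $P^n_{1/\sqrt n}$ has upper limit at most $\sqrt{\mathcal I}/2$.

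Let $\chi$ be a scalar parameter with derivative $\dot\chi\ne0$ along the path, and suppose it has a regular estimator with limit law $\Lambda$. Then $\sqrt n(\widehat\chi-\chi(\theta_0))$ converges to $\Lambda$ under $P_0^n$, and to $\Lambda$ shifted by $\dot\chi$ under $P^n_{1/\sqrt n}$. These two laws are within $\sqrt{\mathcal I}/2$ in total variation. Letting $\mathcal I\to0$ shows that $\Lambda$ is invariant under a nonzero shift, which is impossible.

The first path moves $\rho$ and $\gamma$. The second moves $\beta$ and $\sigma$. ∎

### A.5 Proof of Proposition 6

Let $r_t=y_t-m_t+k_t$, so that $s=r_2-r_1$. Given $A=a$, the sub-density of $(r_1,r_2)$ on $\{D_1D_2=1\}$ is $\prod_tf_\varepsilon(r_t-k_t-a)G(r_t-a)$. If $f_\varepsilon=\varphi_{\sigma^2}$, this is $e^{s\Delta k/2\sigma^2}$ times a symmetric function of $(r_1,r_2)$. This proves (i).

For (ii), view $h$ as a function of $(r_1,r_2)$, and let $\Omega_a(r_1,r_2)=h(r_1,r_2)\prod_tf_\varepsilon(r_t-k_t-a)$. Take for $G$ two step functions and their average. This shows that $\Omega_a(r_1,r_2)+\Omega_a(r_2,r_1)$ integrates to zero over every upper quadrant, so it vanishes almost everywhere. By continuity in $a$, the null set can be chosen independently of $a$.

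Let $\nabla_d$ denote the difference operator with step $d$. For almost all $(r_1,r_2)$ with $h(r_1,r_2)\ne0$, it follows that $\nabla_{r_2-r_1}\nabla_{\Delta k}\log f_\varepsilon$ is a constant function.

The steps $d$ for which $\nabla_d\nabla_{\Delta k}\log f_\varepsilon$ is constant form a closed subgroup of $\mathbb R$. It has positive measure, so it is $\mathbb R$. The values of $\Delta k$ with this property also form a closed subgroup of positive measure. Hence all third differences of the continuous function $\log f_\varepsilon$ vanish, and it is a quadratic polynomial. ∎
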